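\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\trdeg}{trdeg}

\title[A Batyrev--Manin bound in every characteristic]{An upper bound of Batyrev--Manin type over global function fields of every characteristic}
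\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the number of rational points of bounded height on an arbitrary smooth projective variety over a global function field $F$ with constant field $\Fq$. Outside a closed subset of measure zero of the points over a completion of $F$, the exponent of growth is at most the one predicted by Batyrev and Manin, plus an explicit term of size $O(1/\log q)$. There is no condition on the characteristic. Over $\Fq(t)$ the exceptional set is given by one differential equation, and in general it cannot be taken Zariski closed. The bound follows from a geometric theorem, valid over any algebraically closed field: a family of sections whose dimension exceeds the expected one by a fixed proportion of the height satisfies a differential equation of bounded order and degree.
\end{abstract}

\maketitle
\tableofcontents

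\section{Introduction}\label{intro}

Let $q$ be a power of a prime $p$, and let $F$ be the function field of a smooth projective geometrically connected curve $\cC$ over $\Fq$. Throughout, a \emph{smooth projective variety} is geometrically integral and of positive dimension. Let $X\subset\PP^N$ be one over $F$, and put $L=\cO_X(1)$. A point $P\in X(F)$ extends to a morphism $\cC\to\PP^N$, and its height $h(P)$ is the degree of the pullback of $\cO(1)$. For a set $Z$ of points to be discarded, put
\[
\cN_Z(B)=\bigl|\{P\in X(F)\setminus Z\mid q^{h(P)}\le B\}\bigr|.
\]
The growth of this function should be governed by
\[
a(X)=\inf\{b\in\mathbb{Q}_{>0}\mid K_X+bL\text{ is big}\},
\]
which is the Fujita invariant when that invariant is nonnegative. Over number fields, Batyrev and Manin \cite{BM} conjectured that for every $\epsilon>0$ there is a proper Zariski closed $Z$ with
\begin{equation}\label{bm}
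\cN_Z(B)\ll B^{a(X)+\epsilon}.
\end{equation}
For a Fano variety with its anticanonical height this is the linear growth conjecture.

Over $F$ the points of a given height are the $\Fq$-points of a moduli space, and \eqref{bm} reflects the expected dimension of that space. In characteristic $p$, however, inseparable families of curves can cover $X$ and have more than the expected dimension. As a result \eqref{bm} can fail for every proper Zariski closed $Z$, even on a rational Fano variety (see Example~\ref{wild}). This paper shows that the offending families satisfy differential equations, and counts the points that remain when their solutions are removed.

\subsection{Main results}\label{results}

For a place $v$ of $F$, the set $X(F_v)$ is a compact analytic manifold. Call a subset \emph{negligible} if it is closed and has Haar measure zero in every chart. We prove the following in Section~\ref{points}.

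\begin{thm}\label{count}
Let $X\subset\PP^N$ be a smooth projective variety over $F$, cut out by forms of degree at most $d$, where $d\ge1$. For every place $v$ and every $\epsilon>0$ there is a negligible set $Z\subset X(F_v)$ such that
\[
\cN_Z(B)\ll B^{a(X)+\epsilon+(N+1)\log_q d}.
\]
If $F=\Fq(t)$, one may take $Z$ to be the union of a proper Zariski closed set and the solution set of one nontrivial differential equation.
\end{thm}

A negligible set is nowhere dense. Thus if $X(F)$ is dense in $X(F_v)$, as it is when $X$ is rational, then so is the set of points being counted. The numbers $N$, $d$ and $a(X)$ do not change when the constant field is enlarged, which gives the following.

\begin{cor}\label{large}
Let $X$ be as above and let $\epsilon>0$. If $q^r>d^{(N+1)/\epsilon}$, then \eqref{bm} holds over $F\mathbb{F}_{q^r}$ with a negligible $Z$, at any prescribed place. In particular, over every sufficiently large constant field extension, a smooth Fano variety has $O(B^{1+\epsilon})$ points of anticanonical height at most $B$ outside a negligible set.
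\end{cor}

We do not remove the term $(N+1)\log_qd$. For a fixed $q$, Theorem~\ref{count} therefore falls short of the conjectured exponent by that amount. The loss occurs only in passing from dimensions to point counts; the dimension bound, which we state next, has no such term.

Let $k$ be a field. The Hasse derivatives $D_j$ on $k(t)$ are defined by $f(t+s)=\sum_{j\ge0}(D_jf)s^j$. A \emph{coordinate system} $(U,x)$ on a smooth projective variety $X$ of dimension $n$ over $k(t)$ is a dense open set $U$ with an \'etale morphism $x=(x_1,\dots,x_n)\colon U\to\A^n$. For a field extension $k'/k$ and $P\in U(k'(t))$, put
\[
J_\ell(P)=\Bigl(t,\ \bigl(D_j(x_i(P))\bigr)_{1\le i\le n,\ 0\le j\le\ell}\Bigr).
\]
A \emph{differential equation} of order at most $\ell$ is a nonzero polynomial $R\in k[t,T_{ij}]$ in these $1+n(\ell+1)$ variables. Its degree is its total degree, and $P$ \emph{satisfies} it if $R(J_\ell(P))=0$. Finally, let $k_P$ be the smallest field between $k$ and $k'$ with $P\in X(k_P(t))$, and put
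\[
\dim P=\trdeg(k_P/k).
\]
When $P$ is the generic member of an irreducible family of distinct sections, $\dim P$ is the dimension of the family. The expected dimension is the anticanonical height $h_{-K_X}(P)$, up to a bounded quantity.

\begin{thm}\label{dimension}
Let $k$ be algebraically closed, of any characteristic. Let $X$ be a smooth projective variety over $k(t)$, with an ample line bundle $L$ and a coordinate system $(U,x)$. For every $\epsilon>0$ there are constants $\ell,\delta,C$ with the following property. For every extension $k'/k$ and every $P\in U(k'(t))$, either
\[
\dim P\le h_{-K_X}(P)+\epsilon h_L(P)+C,
\]
or $P$ satisfies a differential equation of order at most $\ell$ and degree at most $\delta$.
\end{thm}

For constant varieties this has the following consequence, in which no separability is assumed.

\begin{cor}\label{curves}
Let $X$ be a smooth projective variety over an algebraically closed field, let $L$ be ample, and let $\epsilon>0$. There are $\ell$ and $C$ such that, for every irreducible component $M$ of $\operatorname{Mor}(\PP^1,X)$ whose $\ell$-jets at $0$ are dense in the $\ell$th jet space of $X$ and every $f\in M$,
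\[
-\deg f^*K_X+\dim X\le\dim M\le-\deg f^*K_X+\epsilon\deg f^*L+C.
\]
\end{cor}

\subsection{Previous work}\label{previous}

Asymptotic formulas over global function fields are known for special classes of varieties, among them toric varieties \cite{Bou}, flag varieties \cite{Pey}, hypersurfaces of low degree and certain del Pezzo surfaces. Lehmann and Tanimoto \cite{LT} survey these results. They also formulate a geometric version of Manin's conjecture in characteristic $p$, under an assumption of global $F$-regularity.

The closest antecedent of Theorem~\ref{count} is the work of Glas \cite{Glas}. He showed that bounds for the dimensions of spaces of rational curves give point counts whose exponent approaches the conjectured one as $q$ grows, and we use this idea in Section~\ref{counting}. His applications are to del Pezzo surfaces, cubic hypersurfaces and intersections of two quadrics defined over $\Fq$. For surfaces, the dimension bounds come from Beheshti, Lehmann, Riedl and Tanimoto \cite{BLRT}, who also describe the weak del Pezzo surfaces carrying dominant families of excess dimension. See \cite{dP} for del Pezzo fibrations.

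In arbitrary dimension, Lehmann, Riedl and Tanimoto \cite{LRT} classified the non-free families of sections of complex Fano fibrations using the minimal model program. They deduced a bound of the shape \eqref{bm} for reductions of a fibration over a number field, in the limit where the prime tends to infinity before the height does. In Theorem~\ref{count} the field is fixed, and the characteristic and the variety are arbitrary.

Our main tool is the existence of jet differentials. Demailly \cite{Dem} proved it over $\mathbb{C}$, allowing a twist by a line bundle. Cadorel \cite{Cad1} gave an algebraic proof, and in \cite{Cad2} extended the result to varieties of general type in positive characteristic. Jets of sections of a family appear in Mourougane's work \cite{Mou}. We need a twisted statement over $k(t)$ with its Hasse derivatives, so we include a proof, which follows the method of Demailly and Cadorel. It yields Vojta's canonical height inequality outside a differential equation. The idea of counting points by applying Vojta's inequality to blow-ups is due to McKinnon \cite{McK}, who used it conditionally for K3 surfaces over number fields.

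What we add is a way to apply the inequality to a family of sections. We take $r$ members of the family, translate the variable $t$ independently in each, and use their moduli to make all of them meet moving hyperplanes at the same values of $t$. The resulting point on a blow-up of a product has large canonical height, so it satisfies a differential equation. The incidences can be imposed while keeping the jets of the $r$ members independent, and this converts the equation on the product into one on $X$.

\subsection{Organization}\label{organization}

Section~\ref{prelim} constructs jet differentials and derives the height inequality. Section~\ref{families} proves Theorem~\ref{dimension} and Corollary~\ref{curves}. Both sections are valid in any characteristic. In Section~\ref{points} we turn to finite constant fields, prove Theorem~\ref{count}, and show that derivatives of high order can be necessary.

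\section{Preliminary results}\label{prelim}

In this section $k$ is any field, $K=k(t)$, and $k'$ ranges over all extensions of $k$. We often write line bundles additively.

\subsection{Heights, derivatives and cohomology}\label{basics}

The height of a point of $\PP^N(k'(t))$ is the largest degree in a tuple of coprime polynomials representing it. For a line bundle $M$ on a projective $K$-variety $Y$, we obtain a height $h_M$ on $Y(k'(t))$ by writing $M$ as a difference of very ample bundles. Up to $O(1)$ it is well defined, additive, functorial, and nonnegative off the base locus of $M$. These constants are independent of $k'$, since they come from finitely many polynomial identities over $K$. Heights are unchanged by $k$-embeddings of $k'$ in a larger field.

The $D_j$ are $k'$-linear and commute with translations of $t$. They also preserve the valuation ring $\cO_v$ of every place $v$ of $k'(t)/k'$. Indeed, the homomorphism $f\mapsto f(t+s)$ sends $t$ into $\cO_v[[s]]$ if $v$ is finite, and sends $1/t$ into $\cO_v[[s]]$ if $v=\infty$. The claim follows by localization.

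We will need a standard estimate for cohomology. For $\mathbf a\in\Z^g$ put $|\mathbf a|=\sum|a_j|$.

\begin{lemma}\label{lipschitz}
Let $W$ be a projective $K$-scheme of dimension at most $n$, with line bundles $M_1,\dots,M_g$. Put $h^i(\mathbf a)=h^i(W,\sum a_jM_j)$. Then $h^i(\mathbf a)\ll(1+|\mathbf a|)^n$, and for $n\ge1$
\[
|h^i(\mathbf a)-h^i(\mathbf a')|\ll|\mathbf a-\mathbf a'|\,(1+|\mathbf a|+|\mathbf a'|)^{n-1}.
\]
\end{lemma}

\begin{proof}
The case $n=0$ is clear. For $n\ge1$ the second bound implies the first, and we prove it by induction on $n$. Since $K$ is infinite, we may write $M_j=\cO(H_j-H_j')$ with effective Cartier divisors $H_j,H_j'$. For any line bundle $M$, both $M$ and $M+M_j$ are subsheaves of $M(H_j)$, with quotients $M(H_j)|_{H_j}$ and $M(H_j)|_{H_j'}$. Apply the inductive hypothesis on $H_j$ and $H_j'$, with $\cO(H_j)$ added to the list of bundles. The long exact sequences show that changing one $a_j$ by $1$ changes $h^i(\mathbf a)$ by $O((1+|\mathbf a|)^{n-1})$. Now pass from $\mathbf a$ to $\mathbf a'$ in $|\mathbf a-\mathbf a'|$ such steps.
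\end{proof}

\subsection{Jet differentials and canonical heights}\label{jets}

Let $Y$ be a smooth projective variety of dimension $n$ over $K$. We use the following variant of the Hasse--Schmidt algebras of \cite{Voj}.

\begin{defn}
For an affine open set $\Spec S\subset Y$, let $S_\ell$ be the $S$-algebra generated by symbols $d_jf$, for $f\in S$ and $1\le j\le\ell$, subject to the relations that make
\begin{equation}\label{taylor}
S\longrightarrow S_\ell[s]/(s^{\ell+1}),\qquad f\longmapsto f+\sum_{j=1}^{\ell}(d_jf)s^j
\end{equation}
a ring homomorphism with $d_jf=D_jf$ for $f\in K$.
\end{defn}

A point $P\in(\Spec S)(k'(t))$ gives a homomorphism $S_\ell\to k'(t)$ sending $d_jf$ to $D_j(f(P))$.

Suppose that $x_1,\dots,x_n$ are \'etale coordinates on $\Spec S$. By the infinitesimal lifting property, $S_\ell$ is the polynomial ring over $S$ in the $d_jx_i$. Give $d_jx_i$ weight $j$, and give $S$ weight zero. The series $\sum b_js^j$ in which each $b_j$ has weight at most $j$ form a subring containing the image of $K[x]$. By \'etaleness it contains the image of \eqref{taylor}, so $d_jf$ has weight at most $j$. Two homomorphisms that agree modulo $s^j$ differ modulo $s^{j+1}$ by a derivation, so
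\begin{equation}\label{chain}
d_jf=\sum_i\frac{\partial f}{\partial x_i}\,d_jx_i+(\text{a polynomial over $S$ in the $d_{j'}x_i$ with $j'<j$}).
\end{equation}
The polynomials of weight at most $m$ therefore glue to a vector bundle $\cE_{\ell,m}$ on $Y$. Order monomials lexicographically by $(l_\ell,\dots,l_1)$, where $l_j$ is the total degree in $d_jx_1,\dots,d_jx_n$. By \eqref{chain} this gives a filtration of $\cE_{\ell,m}$, independent of the coordinates, with graded pieces
\begin{equation}\label{graded}
\Sym^{l_1}\Omega^1_Y\otimes\dots\otimes\Sym^{l_\ell}\Omega^1_Y,\qquad l_1+2l_2+\dots+\ell l_\ell\le m.
\end{equation}

\begin{prop}\label{sections}
Let $A$ be an ample line bundle on $Y$ and $b$ a positive integer. There are positive integers $\ell,m,w$ such that $\cE_{\ell,m}\otimes\cO(w(A-bK_Y))$ has a nonzero global section.
\end{prop}

\begin{proof}
Let $Y'$ be the closure of a rational section of the flag bundle of $\Omega^1_Y$. The projection $\mu\colon Y'\to Y$ is birational, and $\mu^*\Omega^1_Y$ has a filtration with line bundle quotients $L_1,\dots,L_n$, whose sum is $\mu^*K_Y$. Since $Y$ is normal, $\mu_*\cO_{Y'}=\cO_Y$. It is thus enough to find a section of the pullback of our bundle.

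By \eqref{graded}, that pullback has a filtration whose graded pieces are line bundles. They are indexed by the arrays $(l_{ij})\in\Z_{\ge0}^{n\ell}$ with $\sum_{i,j}jl_{ij}\le m$, and are given by
\begin{equation}\label{piece}
w\mu^*A+\sum_{i=1}^n\beta_iL_i,\qquad\beta_i=\sum_{j=1}^\ell l_{ij}-bw.
\end{equation}
The long exact sequence shows that $h^0-h^1$ of an extension is at least the sum of $h^0-h^1$ of its two terms. So it suffices to make the average of $h^0-h^1$ over the bundles \eqref{piece} positive.

The sheaf $R^1\mu_*\cO_{Y'}$ is supported in dimension less than $n$. Hence the Leray sequence gives $h^1(w\mu^*A)=O(w^{n-1})$, while $h^0(w\mu^*A)\gg w^n$ for large $w$. By Lemma~\ref{lipschitz} there are constants $c_1,c_2>0$, independent of $\ell$ and $m$, such that for large $w$ each bundle \eqref{piece} satisfies
\begin{equation}\label{morse}
\frac{h^0-h^1}{w^n}\ge c_1-c_2\,\frac{|\beta|}{w}\Bigl(1+\frac{|\beta|}{w}\Bigr)^{n-1}.
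\end{equation}

Put $\nu=n\ell$ and $\lambda=1+\frac12+\dots+\frac1\ell$, and take $w=\lfloor\lambda m/(b(\nu+1))\rfloor$. As $m\to\infty$ with $\ell$ fixed, the points $(u_{ij})=(jl_{ij}/m)$ equidistribute in the simplex $\{u_{ij}\ge0,\ \sum u_{ij}\le1\}$. Moreover $|\beta|/w$ is uniformly approximated by
\[
\eta=b\sum_{i=1}^n|\xi_i-1|,\qquad\text{where}\quad\xi_i=\frac{\nu+1}{\lambda}\sum_{j=1}^\ell\frac{u_{ij}}j.
\]
For the uniform probability measure on the simplex, distinct coordinates $u,u'$ satisfy
\[
\mathbb E(u^g)=\frac{g!\,\nu!}{(\nu+g)!},\qquad\mathbb E(uu')=\frac1{(\nu+1)(\nu+2)}.
\]
In particular the coordinates are negatively correlated, and each has variance at most $(\nu+1)^{-2}$. So $\xi_i$ has mean $1$ and variance at most $\lambda^{-2}\sum j^{-2}\le2\lambda^{-2}$. Minkowski's inequality gives $\mathbb E(\xi_i^g)\le g!$ for every $g\ge1$. Thus, as $\ell\to\infty$, we have $\mathbb E(\eta^2)\to0$ while each moment of $\eta$ stays bounded. By Cauchy--Schwarz we may fix $\ell$ so that
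\[
c_2\,\mathbb E\bigl(\eta(1+\eta)^{n-1}\bigr)<c_1.
\]
The average of \eqref{morse} is then positive for all large $m$.
\end{proof}

\begin{prop}\label{vojta}
Let $A$ be ample on $Y$, let $(U,x)$ be a coordinate system, and let $\epsilon>0$. There are a differential equation $R$ and a constant $C$ such that, for every $k'/k$, every $P\in U(k'(t))$ not satisfying $R$ has
\[
h_{K_Y}(P)\le\epsilon h_A(P)+C.
\]
\end{prop}

\begin{proof}
Take $b\ge1/\epsilon$, let $\sigma$ be a section given by Proposition~\ref{sections}, and put $M=w(A-bK_Y)$. We first show that $\sigma(P)\ne0$ implies $h_M(P)\ge-O(1)$, which gives the stated inequality.

Write $M=M_1-M_2$ with $M_1,M_2$ very ample, and choose bases $(y_i)$ and $(z_j)$ of their spaces of sections. The open set $y_iz_j\ne0$ is affine, with coordinate ring generated by the ratios $y_{i'}/y_i$ and $z_{j'}/z_j$. On it we have $\sigma=\rho_{ij}\,y_i/z_j$, where $\rho_{ij}$ is a polynomial over $K$ in these ratios and their images under $d_1,\dots,d_\ell$. For a place $v$ of $k'(t)/k'$, let $c_v\ge0$ be the largest order of a pole at $v$ of a coefficient of some $\rho_{ij}$. The sum $C_0=\sum_vc_v\deg v$ does not depend on $k'$.

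Represent $(y_i(P))$ and $(z_j(P))$ by tuples of coprime polynomials. This identifies $\sigma(P)$ with an element $f\in k'(t)$. At each $v$, use the chart for which $v(y_i(P))$ and $v(z_j(P))$ are least. The ratios then lie in $\cO_v$, and so do their Hasse derivatives. Therefore
\[
v(f)\ge-c_v+\min_iv(y_i(P))-\min_jv(z_j(P)).
\]
If $f\ne0$, we multiply by $\deg v$ and sum to get $0\ge-C_0-h_{M_1}(P)+h_{M_2}(P)$, as claimed.

It remains to find $R$. Choose a dense affine open set $\Spec S\subset U$ on which $M$ is trivial. There $\sigma$ is a nonzero element of the domain $S_\ell$, which is algebraic over the polynomial ring $K[x_i,d_jx_i]$. The constant term of a relation of least degree for $\sigma$ is a nonzero multiple $R_1$ of $\sigma$ lying in this polynomial ring. Since $U\setminus\Spec S$ has dimension less than $n$, some nonzero $R_0\in K[x]$ vanishes on it. Take $R=R_0R_1$ and clear denominators.
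\end{proof}

\section{Dimensions of families of sections}\label{families}

In this section $k$ is algebraically closed and $X\subset\PP^N$ is a smooth projective variety of dimension $n$ over $k(t)$, with a coordinate system $(U,x)$. If $P\in X(k'(t))$ is represented by coprime polynomials, then $k_P$ is generated by the ratios of their coefficients. In particular
\begin{equation}\label{trivial}
\dim P\le(N+1)(h(P)+1).
\end{equation}
We work in an algebraically closed field $\Omega$ of infinite transcendence degree over $k'$, and we write $\check\PP^N$ for the space of hyperplanes in $\PP^N$.

\subsection{Intermediate incidence results}\label{intermediate}

The first lemma says that all but boundedly many of the moduli of a section can be spent on meeting general hyperplanes, without constraining its jet at a general point.

\begin{lemma}\label{incidence}
Let $P\in U(k'(t))$, let $\theta\in\Omega$ be transcendental over $k_P$, and let $J$ be the value of $J_\ell(P)$ at $t=\theta$. Put
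\[
m=\max\{0,\ \dim P-n(\ell+1)\}.
\]
There is an $\Omega$-point $(\tau_j,H_j)_{1\le j\le m}$ of $(\A^1\times\check\PP^N)^m$, generic over $k(J)$, such that $P(\tau_j)\in H_j$ for every $j$.
\end{lemma}

\begin{proof}
We may assume $m>0$. Put $k_0=k(J)$. Since $k_0k_P=k_P(\theta)$ and $J$ has $1+n(\ell+1)$ coordinates, we have $\trdeg(k_0k_P/k_0)\ge m$. We choose the pairs one at a time so that the fields $k_j=k_{j-1}(\tau_j,H_j)$ satisfy
\[
\trdeg(k_j/k_{j-1})=N+1,\qquad\trdeg(k_jk_P/k_j)\ge m-j.
\]

Suppose that $j<m$ pairs have been chosen, so that $k_P$ is not contained in the algebraic closure $\overline{k_j}$. Choose $\tau$ transcendental over $k_jk_P$. The point $P(\tau)\in\PP^N(\Omega)$ is not algebraic over $k_j(\tau)$. For $\overline{k_j}(\tau)$ is algebraically closed in $(\overline{k_j}k_P)(\tau)$, so otherwise $P(\tau)$ would be defined over $\overline{k_j}(\tau)$, forcing $k_P\subset\overline{k_j}$.

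Choose $H$ generic over $k_jk_P(\tau)$ among the hyperplanes through $P(\tau)$. The locus of $H$ over $\overline{k_j(\tau)}$ is an irreducible subvariety of $\check\PP^N$ containing the hyperplane dual to $P(\tau)$. It cannot equal that hyperplane, which is not defined over $\overline{k_j(\tau)}$. So it is all of $\check\PP^N$. Adjoining $(\tau,H)$ therefore raises the transcendence degree of $k_j$ by $N+1$ and that of $k_jk_P$ by $N$, as required.
\end{proof}

The second lemma provides a smooth center to blow up. For a square matrix $\Lambda$ of size $N+1$, write $\Lambda(y,z)=y^{\mathsf T}\Lambda z$.

\begin{lemma}\label{smooth}
Let $X_1,\dots,X_r\subset\PP^N$ be smooth projective varieties of dimension $n$ over a field. Let $\Lambda_1,\dots,\Lambda_r$ be matrices whose entries are algebraically independent over that field. Then the subscheme
\[
\Sigma=\{(y_1,\dots,y_r,z)\mid\Lambda_i(y_i,z)=0\text{ for all }i\}\subset X_1\times\dots\times X_r\times\PP^N
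\]
is smooth of codimension $r$.
\end{lemma}

\begin{proof}
We work over an algebraic closure and show that the tuples of matrices for which the Jacobian criterion fails are not dense. At a point $(y_i,z)$, in affine charts, the form $\Lambda_i$ has a value $b_i$ and a differential $(\omega_i,\zeta_i)\in T^*_{y_i}X_i\oplus T^*_z\PP^N$. The linear map $\Lambda_i\mapsto(b_i,\omega_i,\zeta_i)$ is surjective, because $\cO(1,1)$ is very ample.

Suppose that the $r$ differentials are dependent at a point of $\Sigma$, and let $I$ be a minimal dependent set of indices. Then $b_i=0$ and $\omega_i=0$ for $i\in I$, the vectors $(\zeta_i)_{i\in I}$ are dependent, and $|I|\le N+1$. At a fixed point of $\prod_{i\in I}X_i\times\PP^N$, these conditions on the matrices have codimension
\[
(n+1)|I|+(N-|I|+1)=n|I|+N+1.
\]
This exceeds the dimension of $\prod_{i\in I}X_i\times\PP^N$, and there are finitely many sets $I$.
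\end{proof}

\subsection{Main dimension results}\label{maindim}

\begin{proof}[Proof of Theorem~\ref{dimension}]
Replacing $L$ by a multiple and decreasing $\epsilon$, we may assume that $L=\cO_X(1)$, $h_L=h$ and $\epsilon\le1$. Fix an integer
\begin{equation}\label{rchoice}
r\ge2(N+1)(N+3)/\epsilon.
\end{equation}

We first construct an auxiliary variety, which does not depend on $P$. Let $\tilde k$ be obtained from $k$ by adjoining independent indeterminates $c_1,\dots,c_r$ and the entries of $r$ generic matrices $\Lambda=(\Lambda_1,\dots,\Lambda_r)$. Let $X_i$ and $U_i$ be the base changes of $X$ and $U$ along the $k$-embedding $k(t)\to\tilde k(t)$ with $t\mapsto t+c_i$. Put
\[
Y_0=X_1\times\dots\times X_r\times\PP^N,\qquad G=\cO_{Y_0}(1,\dots,1).
\]
Let $\pi\colon Y\to Y_0$ be the blow-up along the subscheme $\Sigma$ of Lemma~\ref{smooth}, with exceptional divisor $E$. Then $Y$ is a smooth projective variety over $\tilde k(t)$, and
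\begin{equation}\label{canonical}
K_Y=\pi^*K_{Y_0}+(r-1)E.
\end{equation}
The bundle $\pi^*G-E$ is generated by the products of a form $\Lambda_i(y_i,z)$ with one coordinate from each $y_{i'}$, $i'\ne i$. These sections embed $Y$ in a projective space over $Y_0$, so $A=2\pi^*G-E$ is very ample.

On $(U_1\times\dots\times U_r\times\A^N)\setminus\Sigma$ use the coordinates $x$ on each $U_i$ and the standard coordinates on $\A^N$. Apply Proposition~\ref{vojta} to $Y$, $A$ and $\epsilon/4$, over the field $\tilde k$. We obtain a differential equation $R$, of order at most $\ell$ say. After clearing denominators,
\[
R\in k[c_1,\dots,c_r,\Lambda,t,T^{(1)},\dots,T^{(r)},T^{(0)}],
\]
where $T^{(i)}$ denotes the jet variables of $U_i$ and $T^{(0)}$ those of $\A^N$. The invertible substitution $c_i=t_i-t$ turns $R$ into a nonzero polynomial $R^*$ over $k$ in the disjoint blocks of variables
\[
(t_1,T^{(1)}),\quad\dots,\quad(t_r,T^{(r)}),\quad(t,\Lambda,T^{(0)}).
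\]
Let $\delta$ be its total degree.

Now suppose that $P\in U(k'(t))$ satisfies no differential equation of order at most $\ell$ and degree at most $\delta$. Put $e=h(P)$ and $\kappa=h_{-K_X}(P)$, and take $J$ and $m$ as in Lemma~\ref{incidence}. Let $W\subset\A^{1+n(\ell+1)}$ be the locus of $J$ over $k$. Our assumption says that the polynomials of degree at most $\delta$ inject into $k[W]$.

We use $P$ to build a point of $Y$. Choose independent generic points $J^{(1)},\dots,J^{(r)}\in W(\Omega)$, with first coordinates $\theta_1,\dots,\theta_r$. Then choose
\[
\theta_0\in\Omega,\qquad J^{(0)}\in\Omega^{N(\ell+1)},\qquad(\tau_j,z_j)\in\Omega\times\Omega^N\quad(1\le j\le m),
\]
and values in $\Omega$ for the entries of $\Lambda$, with all coordinates algebraically independent over $k(J^{(1)},\dots,J^{(r)})$. Setting $c_i=\theta_i-\theta_0$ embeds $\tilde k$ in $\Omega$. As $k$ is algebraically closed, evaluation at $(J^{(1)},\dots,J^{(r)})$ is injective on $k[W]^{\otimes r}$. A tensor product of injective linear maps is injective, so
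\begin{equation}\label{nonzero}
R^*(J^{(1)},\dots,J^{(r)},\theta_0,\Lambda,J^{(0)})\ne0.
\end{equation}

Regard $z_j$ as a point of $\A^N\subset\PP^N$, and let $H_{ij}$ be the hyperplane $\Lambda_i(\,\cdot\,,z_j)=0$. For each $i$, the tuple $(\tau_j+c_i,H_{ij})_{1\le j\le m}$ is generic over $k(J^{(i)})$, since $\Lambda_i$ is invertible. Hence a $k$-isomorphism of fields carries $J$ and the tuple of Lemma~\ref{incidence} to $J^{(i)}$ and this tuple. Extend it to an embedding in $\Omega$ of the compositum with $k_P$, and let $P_i\in U(\Omega(t))$ be the image of $P$. Then $P_i$ has the same heights as $P$, and
\[
J_\ell(P_i)\big|_{t=\theta_i}=J^{(i)},\qquad P_i(\tau_j+c_i)\in H_{ij}\quad(1\le j\le m).
\]
By the Chinese remainder theorem there is $z(t)\in\Omega[t]^N$, of degree at most $m+\ell$, such that $z(\tau_j)=z_j$ for all $j$ and the derivatives $D_0z,\dots,D_\ell z$ at $\theta_0$ are given by $J^{(0)}$. Put
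\[
Q=\bigl(P_1(t+c_1),\dots,P_r(t+c_r),z(t)\bigr)\in Y_0(\Omega(t)).
\]

Because $x$ is \'etale, the point $P_1(\theta_1)$ is algebraic over $k(J^{(1)})$. The matrix $\Lambda_1$ is generic over $k(J^{(1)},J^{(0)})$, so $\Lambda_1(P_1(\theta_1),z(\theta_0))\ne0$. Thus $Q\notin\Sigma$, and we may view $Q$ as a point of $Y$. The value of $R(J_\ell(Q))$ at $t=\theta_0$ is the element \eqref{nonzero}. So $Q$ does not satisfy $R$, and
\begin{equation}\label{applied}
h_{K_Y}(Q)\le\frac\epsilon4h_A(Q)+O(1).
\end{equation}
Here and below the implied constants are independent of $P$ and $k'$.

It remains to compute these heights. We have $h_G(Q)=re+h(z)$ and $h(z)\le m+\ell$. Evaluate the generating sections of $\pi^*G-E$ on coprime polynomial coordinates for the factors of $Q$. The results are polynomials of degree at most $h_G(Q)$, not all zero, and all of them vanish at the distinct points $\tau_1,\dots,\tau_m$. Hence $h_{\pi^*G-E}(Q)\le h_G(Q)-m+O(1)$. It follows that
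\[
h_E(Q)\ge m-O(1),\qquad h_A(Q)\le2(re+m)+O(1).
\]
By \eqref{canonical}, the inequality \eqref{applied} now gives
\[
-r\kappa-(N+1)m+(r-1)m\le\frac\epsilon2(re+m)+O(1).
\]
Dividing by $r$ and using \eqref{trivial} and \eqref{rchoice}, we find
\[
m\le\kappa+\frac\epsilon2e+\frac{N+3}{r}\,m+O(1)\le\kappa+\epsilon e+O(1).
\]
Since $\dim P\le m+n(\ell+1)$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{curves}]
The lower bound is Mori's estimate, which holds for every component \cite[II.1.2]{Kol}. For the upper bound, apply Theorem~\ref{dimension} to $X_{k(t)}$, with coordinates defined over the ground field $k$, and to the generic member $P$ of $M$. Suppose that $P$ satisfied an equation $R$ of order at most $\ell$. We may assume that $t$ does not divide $R$. Setting $t=0$ would then give a nonzero polynomial vanishing on the $\ell$-jet of $P$ at $0$, contrary to the density hypothesis.
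\end{proof}

\section{Rational points of bounded height}\label{points}

We now return to global function fields. In this section $K=\Fq(t)$ and $k=\overline{\Fq}$.

\subsection{Solution sets of differential equations}\label{null}

Let $v$ be a place of $K$ and let $\rho$ be a power of $p$. Since $t$ is not a $p$th power in $K_v$, every $f\in K_v$ has a unique expression $f=\sum_{i<\rho}f_i^\rho t^i$ with $f_i\in K_v$. The map $f\mapsto(f_i)$ is an isomorphism of locally compact additive groups, so it preserves sets of measure zero. For $j<\rho$ the formula
\begin{equation}\label{frobenius}
D_jf=\sum_{j\le i<\rho}\binom ijf_i^\rho\,t^{i-j}
\end{equation}
holds on $K$ and extends $D_j$ continuously to $K_v$.

\begin{lemma}\label{negligible}
Let $Y$ be a smooth projective variety over $K$, with a coordinate system $(U,x)$ and a differential equation $R$ of order at most $\ell$. Then
\[
Z_R=(Y\setminus U)(K_v)\cup\{P\in U(K_v)\mid R(J_\ell(P))=0\}
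\]
is a negligible subset of $Y(K_v)$.
\end{lemma}

\begin{proof}
The complement of $Z_R$ is open by continuity. The set $(Y\setminus U)(K_v)$ has measure zero, since it lies locally in the zero set of a nonzero analytic function. The map $x\colon U(K_v)\to K_v^n$ is a local analytic isomorphism, where $n=\dim Y$. So it remains to show that the solutions of $R$ in $K_v^n$ have measure zero.

Take $\rho>\ell$. By \eqref{frobenius}, the vector $(D_jf)_{j<\rho}$ is obtained from $(f_i^\rho)_{i<\rho}$ by a unitriangular matrix over $K$. Hence $R$ becomes a nonzero polynomial in the $n\rho$ components of $x_1,\dots,x_n$, and its zero set has measure zero.
\end{proof}

\subsection{The number of points outside the exceptional set}\label{counting}

We use two familiar consequences of B\'ezout's inequality.

\begin{lemma}\label{bezout}
Let $V\subset\A^\nu_k$ be defined by polynomials of degree at most $d$, where $d\ge1$. The degrees of its irreducible components sum to at most $d^\nu$. Each component $M$ contains at most $\deg(M)\,q^{\dim M}$ points of $\Fq^\nu$.
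\end{lemma}

\begin{proof}
The sum of $\deg(M)\,d^{\dim M}$ over the components of a closed set does not increase when we intersect with a hypersurface of degree at most $d$. This gives the first claim. If $\dim M>0$, some coordinate is nonconstant on $M$. Intersect $M$ with the $q$ hyperplanes on which that coordinate takes a value in $\Fq$, and induct on the dimension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{count}]
We first pass to a variety over $K$. Choose a nonconstant $t\in F$ whose only pole is $v$. After extracting $p$th roots we may assume that $t$ is not a $p$th power, so that $F/K$ is separable. Let $Y$ be the Weil restriction of $X$ from $F$ to $K$. It is a smooth projective variety, being geometrically the product of the conjugates of $X$. We have
\[
Y(K)=X(F),\qquad Y(K_\infty)=X(F_v),
\]
and the second identification preserves negligible sets. If $F$ is given as $\Fq(t)$, we instead take $Y=X$ and work at the given place $v$.

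Let $L_Y$ be the ample bundle on $Y$ that is geometrically the external product of the conjugates of $L$. For any extension $k'/\Fq$, a point $P\in Y(k'(t))$ defines a morphism $\cC_{k'}\to\PP^N$. Its degree $h(P)$ is the sum of the heights, relative to $k'(t)$, of the conjugate points. Therefore $h_{L_Y}(P)=h(P)+O(1)$.

Fix a rational number $b$ with $a(X)<b<a(X)+\epsilon/2$. The class $K_Y+bL_Y$ is geometrically an external product of big classes, so it has an effective multiple. Choose a coordinate system $(U,x)$ on $Y$, defined over $K$, with $U$ disjoint from the support of that divisor. Then
\begin{equation}\label{effective}
h_{-K_Y}(P)\le b\,h(P)+O(1)\qquad\text{for all }P\in U(k'(t)).
\end{equation}

Apply Theorem~\ref{dimension} to $Y_{k(t)}$, $L_Y$ and $\epsilon/2$, obtaining $\ell$ and $\delta$. There are finitely many differential equations over $\Fq$ of order at most $\ell$ and degree at most $\delta$. Let $R$ be their product and put $Z=Z_R$, which is negligible by Lemma~\ref{negligible}. A point $P\in Y(K)\setminus Z$ lies in $U$, and satisfies no equation of order at most $\ell$ and degree at most $\delta$ even with coefficients in $k$. To see this, expand the coefficients in a basis of $k$ over $\Fq$, which is linearly independent over $K$.

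We now count such points of height $e$. Each is given by a line bundle $\mathcal L$ of degree $e$ on $\cC$ and a tuple $\mathbf s\in H^0(\cC,\mathcal L)^{N+1}$ with no common zero. There are at most $|\Pic^0(\cC)|$ choices of $\mathcal L$, and for each the tuples form an affine space of dimension at most $(N+1)(e+1)$. The condition that $\mathbf s$ satisfy the equations of $X$ defines a closed subset $V$ of this space, cut out by polynomials of degree at most $d$.

Let $M$ be an irreducible component of $V_k$ containing the tuple $\mathbf s$ of a point $P\in Y(K)\setminus Z$. We claim that
\begin{equation}\label{component}
\dim M\le(a(X)+\epsilon)e+O(1).
\end{equation}
Let $M^\circ\subset M$ be the open set of tuples with no common zero. The universal tuple gives a morphism $M^\circ\times_k\Spec k(t)\to Y_{k(t)}$. Its generic member is a point $P'\in Y(k(M)(t))$ with $h(P')=e$. It lies in $U$ because $P$ does. A morphism to $\PP^N$ determines its tuple of sections up to a constant factor, so $\dim M\le\dim P'+1$.

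Let $\mathfrak m$ be the maximal ideal of $\cO_{M,\mathbf s}$. The functions $x_i(P')$ lie in the localization of $\cO_{M,\mathbf s}[t]$ at $\mathfrak m[t]$, and reduce to the $x_i(P)$. The Hasse derivatives preserve this local ring and commute with reduction. So every differential equation over $k$ satisfied by $P'$ is also satisfied by $P$. The second alternative of Theorem~\ref{dimension} therefore fails for $P'$. The first alternative, together with \eqref{effective}, gives \eqref{component}.

By Lemma~\ref{bezout} and \eqref{component}, the number of points of $X(F)\setminus Z$ of height $e$ is
\[
\ll d^{(N+1)e}\,q^{(a(X)+\epsilon)e}.
\]
Summing over $0\le e\le\log_qB$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{large}]
Apply Theorem~\ref{count} over $F\mathbb F_{q^r}$, with the positive number $\epsilon-(N+1)\log_{q^r}d$ in place of $\epsilon$. If $X$ is Fano, embed it by a very ample multiple $-gK_X$. Then $a(X)=1/g$ and the anticanonical height of $P$ is $q^{h(P)/g}$. Now use the first assertion with $\epsilon/g$.
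\end{proof}

\subsection{An example and a conjecture}\label{sharp}

The next example shows that in every characteristic Theorem~\ref{count} would be false with $Z$ Zariski closed. It also shows that there is no absolute bound on the order of the equation.

\begin{example}\label{wild}
Let $X\subset\PP^p\times\PP^p$ be the hypersurface
\[
x_0y_0^p+\dots+x_py_p^p=0
\]
over $K$. It is a projective bundle over the second factor, hence smooth and rational. Embed it by the very ample bundle $-K_X=\cO(p,1)$, so that $a(X)=1$. The integers $N$ and $d$ depend only on $p$. The exponent in Theorem~\ref{count} is thus less than $2$ when $q$ is large and $\epsilon$ is small.

The open set $U$ given by $x_p=y_0=1$ is an affine space with coordinates $x_1,\dots,x_{p-1}$ and $y_1,\dots,y_p$. Let $R$ be any differential equation in these coordinates of order at most $p-2$. By \eqref{frobenius}, and because the field of $p$th powers in $K$ is infinite, there is $P\in U(K)\setminus Z_R$ with
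\[
x_i=\sum_{j=0}^{p-2}a_{ij}^pt^j,\qquad a_{ij}\in K,
\]
for $1\le i\le p-1$. The coordinates $x_p=1$ and $x_0=-\sum_{i\ge1}x_iy_i^p$ then have the same form. For this $x$ the equation of $X$ reads
\[
\sum_{j=0}^{p-2}t^j\Bigl(\sum_{i=0}^pa_{ij}y_i\Bigr)^p=0.
\]
Its $K$-rational solutions are the points of a linear subspace of $\PP^p$ of codimension at most $p-1$. So $P$ lies on a $K$-rational line in $X$ of anticanonical degree $1$.

Since $Z_R$ is closed, a $v$-adic neighborhood of $P$ in this line misses $Z_R$. Finitely many translates of that neighborhood by $\mathrm{PGL}_2(K)$ cover $\PP^1(K_v)$, and each translation changes $h$ by a bounded amount. Hence $\cN_{Z_R}(B)\gg B^2$. An equation as in Theorem~\ref{count} must therefore have order at least $p-1$. Taking $R$ of order zero shows that no proper Zariski closed set will do.
\end{example}

The term $(N+1)\log_qd$ entered only through Lemma~\ref{bezout}, which counts components over $k$ whether or not they have many $\Fq$-points. We expect that it can be dropped.

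\begin{conj}
For every smooth projective variety $X\subset\PP^N$ over a global function field $F$, every place $v$ and every $\epsilon>0$, the bound \eqref{bm} holds for some negligible set $Z\subset X(F_v)$.
\end{conj}

\end{document}
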